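\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Self-equivalences of elliptic spaces and manifolds]{The groups of self-homotopy equivalences of elliptic spaces and of rational homology spheres}
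\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the groups of self-homotopy equivalences of rational elliptic spaces are exactly the groups of rational points of linear algebraic groups over $\Q$. We also realize finite groups with no localization at all: each of them is the group of self-homotopy equivalences of infinitely many closed, simply connected, smooth manifolds of dimension $26$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\E(X)$ be the group of homotopy classes of self-equivalences of a simply connected CW-complex $X$. Kahn's realizability problem asks which groups arise in this way \cite{A1, ka1, ka3}. Arkowitz and Lupton \cite{AL} found rational spaces for which $\E(X)$ has order one or two, and Costoya and Viruel \cite{CV} proved that all finite groups are realized by rational elliptic spaces.

This theorem has been extended in several directions. The spaces can be taken highly connected \cite{CMV}. The orthogonal groups of certain families of rational forms are realized by rational spaces \cite{CV2}. More recently, Bai, Liu and Yang \cite{BLY}, correcting and extending an argument of Benkhalifa \cite{Be}, realized an arbitrary group by a complex localized at a subring of $\Q$ in which all small primes are invertible. These works leave two questions open. The first is to find all the groups that elliptic spaces realize. The second is whether a finite group can be realized by a finite complex, or by a closed manifold, rather than by a localization of one.

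We answer both. The first answer is the following.

\begin{theorem}\label{thmelliptic}
A group $G$ is isomorphic to $\E(X)$ for some simply connected rational elliptic space $X$ if and only if it is isomorphic to the group of rational points of a linear algebraic group over $\Q$. In that case there are infinitely many such $X$, of arbitrarily high connectivity, each of them the rationalization of a closed simply connected smooth manifold.
\end{theorem}

The necessity of the condition is due to Sullivan \cite[Theorem 6.1]{Su} and Wilkerson \cite{Wi}; what we prove is its sufficiency. The algebraic group need not be connected or reductive, and the theorem of Costoya and Viruel is the case of finite groups. As in \cite{CV}, we build on top of a homotopically rigid Sullivan algebra. The role played there by graphs is played here by algebras, not necessarily associative, through the following result \cite[Corollary 1]{GP}.

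\begin{theorem}[Gordeev--Popov]\label{GP}
For every linear algebraic group $\mathbf G$ over $\Q$ there is a finite-dimensional simple $\Q$-algebra $A$ with $\Aut(A)\cong\mathbf G(\Q)$.
\end{theorem}

Our second answer is integral.

\begin{theorem}\label{thmmanifold}
Let $G$ be a finite group and $p\geq5$ a prime. There are infinitely many pairwise non homotopy equivalent closed smooth manifolds $M$ with $\E(M)\cong G$. They are $(2p-3)$-connected rational homology spheres of dimension $6p-4$, and each of their self-equivalences is homotopic to a diffeomorphism.
\end{theorem}

These manifolds are rationally elliptic, and for $p=5$ they have dimension $26$ whatever the group. Since $\E(M)$ is finite for every simply connected rational homology sphere \cite[\S10]{Su}, this too is a complete list of the groups that occur. The trivial group gives compact examples for Kahn's problem on homotopically rigid spaces \cite[Problem 3]{ka3}.

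\begin{corollary}
There are infinitely many closed simply connected smooth $26$-manifolds all of whose self-equivalences are homotopic to the identity.
\end{corollary}

The obstacle to an integral statement is the torsion in the homotopy groups of spheres. We avoid most of it by using manifolds that are homotopy spheres away from $p$, and we use what remains, through the Steenrod operation $P^1$, to remove the symmetries that cup products alone would allow. Theorem \ref{thmmanifold} is deduced from a computation of $\E(M)$ in terms of two multilinear forms (Theorem \ref{thmforms}) and, as in \cite{CV}, from Frucht's theorem \cite{Fr1, Fr2}.

\begin{theorem}[Frucht]\label{Frucht}
Every finite group is the automorphism group of infinitely many non-isomorphic finite connected simple graphs.
\end{theorem}

In Section \ref{secell} we attach an elliptic Sullivan algebra to every finite-dimensional algebra and prove Theorem \ref{thmelliptic}. In Section \ref{secman}, which is independent of it, we attach a manifold to a pair of forms over $\F_p$ and compute its self-equivalences. In Section \ref{secgraph} we encode graphs by such forms and prove Theorem \ref{thmmanifold}.

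Our reference for rational homotopy theory is \cite{FHT}, and for surgery we use \cite{Br, Wa}. Minimal Sullivan algebras are simply connected and of finite type. For such an algebra $\M$, the group $\E(\M)$ of homotopy classes of automorphisms is anti-isomorphic, hence isomorphic, to the group of self-equivalences of the corresponding rational space. Homology has integer coefficients unless others are shown.

\section{From algebras to elliptic Sullivan algebras}\label{secell}

A minimal algebra is elliptic if it is finitely generated and has finite-dimensional cohomology. Its cohomology then satisfies Poincar\'e duality, with formal dimension $\sum\deg y_i-\sum(\deg x_j-1)$, where the $y_i$ are the odd generators and the $x_j$ the even ones \cite[\S32]{FHT}. Homotopic morphisms of minimal algebras have the same linear part. We shall also use two standard facts.
\begin{enumerate}
\item[(H1)] Let $\B\subset\M$ be generated by the generators up to some degree, and let $f$ be a morphism defined on $\M$. Any homotopy starting at $f|_\B$ extends to a homotopy starting at $f$.
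\item[(H2)] Let $f,g$ be morphisms defined on $\B\otimes\Lambda W$, where $dW\subset\B$. If they agree on $\B$ and $f(w)-g(w)=dm_w$ for each $w$ in a basis of $W$, then $f\simeq g$. A homotopy is given by $w\mapsto g(w)+d(tm_w)$.
\end{enumerate}

The next construction is that of \cite[Proposition 3.1 and Lemma 3.2]{CV}. We include the short argument in the form we need.

\begin{lemma}\label{tilde}
Let $\B$ be an elliptic minimal algebra of even formal dimension $e$, generated in degrees less than $e-1$. Let $\widetilde\B=\B\otimes\Lambda y$, where $dy$ represents the fundamental class of $\B$. Then $\widetilde\B$ is an elliptic minimal algebra of formal dimension $2e-1$, and $\E(\widetilde\B)\cong\E(\B)$.
\end{lemma}

\begin{proof}
The first assertion is clear, since $y$ is odd and $dy$ is decomposable. By degrees, automorphisms and homotopies of $\widetilde\B$ restrict to $\B$, which gives a homomorphism $\E(\widetilde\B)\to\E(\B)$. An automorphism $f$ of $\B$ satisfies $f(dy)=a\,dy+dm$ with $a\neq0$, and extends by $f(y)=ay+m$. So the homomorphism is onto. If $f$ lies in its kernel, we may assume $f|_\B=\id$ by (H1). Then $f(y)-y$ is a cocycle of $\B$ of degree $e-1$. It is exact because $H^{e-1}(\B)$ is dual to $H^1(\B)=0$. Hence $f\simeq\id$ by (H2).
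\end{proof}

For each even $k>4$, Costoya, M\'endez and Viruel \cite[Definition 1.1 and Theorem 1.6]{CMV} construct a minimal algebra $\B_k$ with $\E(\B_k)=1$. It has even generators $x_1,x_2$ of degrees $5k-2$ and $6k-2$, and odd generators of degrees $21k-9$, $22k-9$, $23k-9$ and $15k^2-11k+1$. Among the differentials of its associated pure algebra are $x_1^3x_2$ and $x_1^{3k-1}+x_2^{(5k-2)/2}$, whose only common zero is the origin. So $\B_k$ is elliptic \cite[Proposition 32.4]{FHT}, of even formal dimension $15k^2+44k-20$.

We fix $k$ and put $\C=\widetilde{\B}_k$. By Lemma \ref{tilde}, $\C$ is elliptic, $\E(\C)=1$, the formal dimension $D$ of $\C$ is odd, and $\C$ is generated in degrees less than $D$. Let $\omega\in\C^D$ represent the fundamental class. Since $D$ is odd, $\omega^2=0$.

\begin{definition}
Let $A$ be a $\Q$-algebra with basis $e_1,\dots,e_r$, $r\geq1$, and products $e_ie_j=\sum_l\gamma_{ij}^le_l$. Let $N$ be the graded vector space with basis
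\begin{alignat*}{2}
&x, &&\deg x=24D,\\
&u_j, &&\deg u_j=jD,\quad j\in\{27,29,31,33,39,41,43,45\},\\
&a_i,b_i,c_i,\qquad &&\deg a_i=35D,\quad\deg b_i=47D,\quad\deg c_i=37D,\quad 1\leq i\leq r.
\end{alignat*}
Put $\Pi_1=\sum a_ic_i$, $\Pi_2=\sum b_ic_i$ and $\mu=\sum\gamma_{ij}^la_ib_jc_l$. The minimal algebra attached to $A$ is
\[
\M_A=\C\otimes\Lambda N\otimes\Lambda z,\qquad dN=0,\quad \deg z=144D-1,\quad dz=F,
\]
where
\begin{align*}
F={}&x^6+x^3(u_{27}u_{45}+u_{29}u_{43}+u_{31}u_{41}+u_{33}u_{39})\\
&+x^2\omega u_{27}u_{29}u_{39}+x\omega u_{31}u_{43}u_{45}+x\omega u_{33}u_{41}u_{45}\\
&+u_{27}u_{33}u_{41}u_{43}+xu_{27}u_{29}u_{31}u_{33}\\
&+x^3\Pi_1+u_{27}u_{33}\Pi_2+x\omega\mu.
\end{align*}
\end{definition}

The generators that carry $A$ have odd degree. This is why ellipticity puts no condition on $A$.

\begin{lemma}\label{elliptic}
The algebra $\M_A$ is elliptic, of formal dimension $(409+119r)D$.
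\end{lemma}

\begin{proof}
Every term of $F$ other than $x^6$ involves an odd generator. The pure algebra associated with $\M_A$ is therefore the tensor product of that of $\C$, of $\Lambda(x,z)$ with $dz=x^6$, and of a finite-dimensional exterior algebra. Its cohomology is finite-dimensional, and \cite[Proposition 32.4]{FHT} applies. The formal dimension is $D+288D+119rD+(144D-1)-(24D-1)$.
\end{proof}

We identify the span of the $c_i$ with $A$, and the spans of the $a_i$ and of the $b_i$ with the dual $A^*$. Then $\Pi_1$ and $\Pi_2$ are the identity tensor in $A^*\otimes A$, and $\mu\in A^*\otimes A^*\otimes A$ is the multiplication. Each $\sigma\in\Aut(A)$ acts on these spaces and fixes the three tensors. It thus gives an automorphism $f_\sigma$ of $\M_A$ that fixes $\C$, $x$, $z$ and the $u_j$.

Write $R=(\Q\oplus\Q\omega)\otimes\Lambda N$. This is a subalgebra of cocycles, and it contains $F$.

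\begin{lemma}\label{linear}
Let $g$ be a graded linear automorphism of $N$, extended to $R$ by $g(\omega)=\omega$. If $g(F)=\lambda F$ with $\lambda\in\Q$, then $\lambda=1$ and $g=f_\sigma|_N$ for some $\sigma\in\Aut(A)$.
\end{lemma}

\begin{proof}
By degrees, $g(x)=tx$ and $g(u_j)=t_ju_j$ with nonzero scalars, and $g$ preserves the spans of the $a_i$, of the $b_i$ and of the $c_i$. Hence $g$ preserves the multigrading of $R$ by the number of factors of each kind. The displayed terms of $F$ have distinct multidegrees, so each of them is multiplied by $\lambda$.

The first line of $F$ gives $\lambda=t^6$ and $t_jt_{72-j}=t^3$. Using this to eliminate $t_{39},t_{41},t_{43},t_{45}$, the next five terms give, in order,
\begin{gather*}
t_{27}t_{29}=t\,t_{33},\qquad t_{27}t_{29}=t\,t_{31},\qquad t_{27}t_{31}=t\,t_{33},\\
t_{27}t_{33}=t_{29}t_{31},\qquad t_{27}t_{29}t_{31}t_{33}=t^5.
\end{gather*}
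The first two equations show that $t_{31}=t_{33}$. The third then gives $t_{27}=t$, the fourth $t_{29}=t$, and the first $t_{33}=t$. The fifth becomes $t^4=t^5$. Thus $t$, $\lambda$ and all the $t_j$ equal $1$.

The last line of $F$ now shows that $g$ fixes $\Pi_1$, $\Pi_2$ and $\mu$. Let $\sigma\in\GL(A)$ be its action on the span of the $c_i$. As $\Pi_1$ and $\Pi_2$ are fixed, $g$ acts on both copies of $A^*$ by the contragredient of $\sigma$. As $\mu$ is fixed, $\sigma\in\Aut(A)$.
\end{proof}

\begin{lemma}\label{homotopy}
Every automorphism $f$ of $\M_A$ is homotopic to some $f_\sigma$.
\end{lemma}

\begin{proof}
Put $\M'=\C\otimes\Lambda N$. The cohomology of $\C$ vanishes above degree $D$ and in degree $D-1$, while $\Lambda N$ lies in degrees divisible by $D$. Therefore, for every $j$,
\begin{equation}\label{cohom}
H^{jD}(\M')=R^{jD}\qquad\text{and}\qquad H^{jD-1}(\M')=0.
\end{equation}
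Measure degrees in units of $D$. A nonzero product of two or more elements among $\omega$ and the basis of $N$ has degree $25$, or even degree at least $28$, or degree at least $48$. The basis of $N$ lies in degree $24$ and in odd degrees between $27$ and $47$. Hence $R$ and $N$ coincide in every degree in which $N$ is nonzero.

By degrees, $f$ restricts to automorphisms of $\C$ and of $\M'$. Since $\E(\C)=1$, we may assume by (H1) that $f|_\C=\id$. For $v\in N$, the cocycle $f(v)$ is then cohomologous in $\M'$ to an element $g(v)\in N$, by \eqref{cohom} and the previous paragraph. The map $g$ is the linear part of $f$ on $N$, so it is invertible. By (H2) and (H1) we may assume further that $f|_N=g$.

Now write $f(z)=\lambda z+m$ with $m\in\M'$. Then $g(F)-\lambda F=dm$. The left side belongs to $R$, so it vanishes by \eqref{cohom}. Lemma \ref{linear} gives $\lambda=1$ and $g=f_\sigma|_N$. Finally, $m$ is a cocycle of degree $144D-1$, hence exact by \eqref{cohom}, and $f\simeq f_\sigma$ by (H2).
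\end{proof}

The map $\sigma\mapsto f_\sigma$ is a homomorphism, and distinct $f_\sigma$ have distinct linear parts. We have proved the following.

\begin{theorem}\label{thmalgebra}
For every nonzero finite-dimensional $\Q$-algebra $A$, the minimal algebra $\M_A$ is elliptic and $\E(\M_A)\cong\Aut(A)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmelliptic}]
If $\M$ is a finitely generated minimal algebra, $\E(\M)$ is the group of rational points of a linear algebraic group over $\Q$ \cite[Theorem 6.1]{Su}. Conversely, Theorems \ref{GP} and \ref{thmalgebra} realize any such group by some $\M_A$. If the formal dimension of $\M_A$ is even, we replace it by $\widetilde\M_A$, which has the same group by Lemmas \ref{tilde} and \ref{elliptic}. The formal dimension is now odd, so the algebra is the minimal model of a closed simply connected smooth manifold, by the theorem of Barge and Sullivan \cite{Ba}, \cite[Theorem 13.2]{Su}. Its lowest generator has degree $5k-2$, and $k$ is any even integer greater than $4$.
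\end{proof}

\section{From forms to closed manifolds}\label{secman}

Fix a prime $p\geq5$ and put
\[
q=2p-2,\qquad n=3q+2=6p-4,\qquad m=n/2.
\]
Then $q\geq8$, $n\equiv2\pmod4$, and $q+2<m<2q-1$. We recall that for $0<t\leq2q+2$ the $p$-local stable stem $\pi_t^s$ is $\Z/p$ if $t=q-1$ or $t=2q-1$, and is zero otherwise. The first of these groups is detected by $P^1$ \cite[Chapter 1]{Ra}.

Let $U$ be a finite-dimensional $\F_p$-vector space. A \emph{pair of forms} on $U$ consists of an alternating trilinear form $\theta$ and a symmetric bilinear form $B$. We let $\Aut^\pm(\theta,B)$ be the group of all $(h,\varepsilon)\in\GL(U)\times\{\pm1\}$ such that
\[
\theta(ha,hb,hc)=\varepsilon\,\theta(a,b,c),\qquad B(ha,hb)=\varepsilon B(a,b)\qquad(a,b,c\in U).
\]

\begin{theorem}\label{thmforms}
For every pair of forms $(\theta,B)$ on $U$ there is a closed, smooth, $(q-1)$-connected rational homology $n$-sphere $M$ with $H^q(M;\F_p)\cong U$ and
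\[
\E(M)\cong\Aut^\pm(\theta,B).
\]
Every self-equivalence of $M$ is homotopic to a diffeomorphism.
\end{theorem}

We obtain $M$ and its symmetries from bordism over an Eilenberg--MacLane space, in the spirit of Kreck's modified surgery \cite{Kr}. Let $V$ be the dual of $U$ and $K=K(V,q)$, so that $H^q(K;\F_p)=U$. The reduced stable homotopy group $\pi_n^s(K)$ is the group of bordism classes of maps $\varphi\colon L\to K$, where $L$ is a closed stably framed $n$-manifold that is a framed boundary. To such a map we attach
\begin{equation}\label{forms}
\begin{aligned}
\theta(a,b,c)&=\langle a\cdot\beta b\cdot\beta c,\ \varphi_*[L]\rangle,\\
B(a,b)&=\langle\beta a\cdot P^1\beta b,\ \varphi_*[L]\rangle,
\end{aligned}
\end{equation}
where $\beta$ is the mod $p$ Bockstein.

\begin{lemma}\label{bordism}
The formulas \eqref{forms} define an isomorphism from $\pi_n^s(K)$ to the group of pairs of forms on $U$. Moreover, $H_j(K)=0$ for $q<j<2q$.
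\end{lemma}

\begin{proof}
Write $H^j=H^j(K;\F_p)$. By Cartan's computation \cite{Ca}, in degrees less than $4q$ the algebra $H^*$ is free graded commutative on the classes
\[
a,\quad P^1a,\quad P^1\beta a,\quad P^2a,\quad P^2\beta a,
\]
of degrees $q$, $2q$, $2q+1$, $3q$, $3q+1$, and on their Bocksteins, where $a$ runs through a basis of $U$. In particular, $H^j=0$ for $q+1<j<2q$ and for $2q+2<j<3q$. The generators come in pairs $(y,\beta y)$, and $n+2<4q<pq$, so the $\beta$-cohomology vanishes in degrees $1,\dots,n+1$. Hence the reduced integral homology of $K$ is killed by $p$ up to degree $n$. This gives the last assertion, and it identifies $H_n(K)$ with the space of linear functionals on $H^n$ that vanish on $\beta H^{n-1}$.

Consider the Atiyah--Hirzebruch spectral sequence for $\pi_*^s(K)$, all of whose terms are $p$-groups. In total degree $n$, the terms other than $H_n(K)$ are dual to $H^{2q+3}$ and $H^{q+3}$, so they vanish. The differentials leaving $H_n(K)$ land in the duals of $H^{2q+2}$ and of $H^{q+2}=0$, and the first is dual to $P^1$ up to a unit. Thus the Hurewicz map identifies $\pi_n^s(K)$ with the space of functionals $\lambda$ on $H^n$ that vanish on $\beta H^{n-1}+P^1H^{2q+2}$.

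The space $H^n$ is the direct sum of a copy of $U$, three copies of $U\otimes U$ and a copy of $U\otimes\Lambda^2U$, spanned respectively by the classes
\[
\beta P^2\beta a,\qquad a\cdot\beta P^1\beta b,\qquad\beta a\cdot\beta P^1b,\qquad\beta a\cdot P^1\beta b,\qquad a\cdot\beta b\cdot\beta c.
\]
The space $H^{n-1}$ is spanned by $\beta P^2a$, $P^2\beta a$, $a\cdot\beta P^1b$, $\beta a\cdot P^1b$, $a\cdot P^1\beta b$ and $ab\cdot\beta c$. Therefore $\beta H^{n-1}$ is spanned by
\begin{gather*}
\beta P^2\beta a,\qquad\beta a\cdot\beta P^1b,\qquad a\cdot\beta P^1\beta b+\beta a\cdot P^1\beta b,\\
a\cdot\beta b\cdot\beta c+b\cdot\beta a\cdot\beta c.
\end{gather*}
The space $H^{2q+2}$ is spanned by $\beta P^1\beta a$ and $\beta a\cdot\beta b$. By the Adem and Cartan formulas, their images under $P^1$ are
\[
\beta P^2\beta a\qquad\text{and}\qquad\beta a\cdot P^1\beta b-\beta b\cdot P^1\beta a.
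\]
So $\lambda$ is determined by its values $B$ and $\theta$ on the last two summands of $H^n$. The only conditions on them are that $B$ be symmetric and that $\theta$, already alternating in its last two variables, be alternating in the first two.
\end{proof}

\begin{definition}
A closed stably framed $n$-manifold $M$ with a map $\varphi\colon M\to K$ is \emph{reduced} if $M$ is simply connected, $\varphi$ induces an isomorphism on $H_q$, and $H_i(M)=0$ for $0<i\leq m$, $i\neq q$.
\end{definition}

By Poincar\'e duality, the nonzero homology groups of a reduced manifold are
\begin{equation}\label{homology}
H_0=\Z,\qquad H_q=V,\qquad H_{2q+1}\cong H^{q+1}=\Ext(V,\Z),\qquad H_n=\Z.
\end{equation}

\begin{lemma}\label{existence}
Every element of $\pi_n^s(K)$ is represented by a reduced manifold.
\end{lemma}

\begin{proof}
Take a representative $\varphi\colon L\to K$. By surgery below the middle dimension \cite[Theorem 1.2]{Wa}, we may assume that $\varphi$ is $m$-connected. Then $L$ is simply connected and $H_i(L)\cong H_i(K)$ for $i<m$. In particular $H_{m-1}(L)=0$, so $H_m(L)\cong H^m(L)$ is free. The homotopy and homology groups of $K$ vanish in degrees $m$ and $m+1$, so the relative Hurewicz theorem gives
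\[
\pi_m(L)\cong\pi_{m+1}(K,L)\cong H_{m+1}(K,L)\cong H_m(L).
\]
Attach $(m+1)$-cells to $L$ along a basis of this group, and call the result $Y$. Then $H_m(Y)=H^m(Y)=0$, and $L\to Y$ is an isomorphism on homology and cohomology in every other degree. Hence $Y$ is a simply connected Poincar\'e complex with homology \eqref{homology}. The map $\varphi$ extends over $Y$ because $\pi_m(K)=0$.

The framing makes $L\to Y$ a degree one normal map, with the trivial bundle over $Y$. Since $n\equiv2\pmod4$, its surgery obstruction is the Kervaire invariant, that is, the Arf invariant of a quadratic form on the mod $2$ surgery kernel \cite[\S III.4]{Br}. A degree one map $Y\to S^n$ is a mod $2$ homology equivalence, and composing with it changes neither this kernel nor the form. The obstruction is therefore the Kervaire invariant of the framed manifold $L$, which is zero because $L$ bounds. So $L\to Y$ is normally bordant to a homotopy equivalence $M\to Y$. The normal bordism is a framed bordism over $K$, and $M$ is reduced.
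\end{proof}

Our next task is to show that the self-maps of a reduced manifold are detected by homology.

\begin{lemma}\label{hurewicz}
Let $M$ be reduced.
\begin{enumerate}
\item $\pi_i(M)=0$ for $q<i<2q-1$.
\item The Hurewicz map $\pi_i(M)\to H_i(M)$ is injective for $i=2q+1$, $2q+2$ and $3q+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{homology} and Lemma \ref{bordism}, $\varphi$ is an isomorphism on $H_j$ for $j<2q$. It is thus $(2q-1)$-connected, which gives (1).

After inverting $p$ the space $M$ is $(n-1)$-connected, and (2) follows from the Hurewicz theorem. So we localize all groups at $p$. We use the Goodwillie tower of the identity \cite{Go, Jo},
\[
M\to\cdots\to T_3M\to T_2M\to T_1M=\Omega^\infty\Sigma^\infty M.
\]
The fibre of $T_kM\to T_{k-1}M$ is $\Omega^\infty(\partial_k\wedge M^{\wedge k})_{h\Sigma_k}$, where the spectrum $\partial_k$ is non-equivariantly a wedge of copies of $S^{1-k}$. Since $M$ is $(q-1)$-connected, $M\to T_3M$ is $(4q-3)$-connected, and $4q-3>n$. For $k=2,3$ the order of $\Sigma_k$ is prime to $p$, so $\pi_i$ of the fibre is a quotient of a sum of copies of $\pi^s_{i+k-1}(M^{\wedge k})$. It suffices then to show that $\pi_i^s(M)\to H_i(M)$ is injective and that
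\[
\pi^s_{i+1}(M^{\wedge2})=\pi^s_{i+2}(M^{\wedge3})=0.
\]

The K\"unneth formula locates the reduced homology of $M^{\wedge k}$ in the degrees shown below. The last column lists the values of $j=i+k-1$.
{\small
\[
\begin{array}{c|l|l|l}
k&\text{integral homology}&\text{mod $p$ homology}&j\\\hline
1&q,\ 2q+1,&q,\ q+1,\ 2q+1,&2q+1,\ 2q+2,\\
&3q+2&2q+2,\ 3q+2&3q+2\\\hline
2&2q,\ 2q+1,\ 3q+1,&2q,\ 2q+1,\ 2q+2,&2q+2,\ 2q+3,\\
&3q+2,\ \geq4q+2&\geq3q+1&3q+3\\\hline
3&3q,\ 3q+1,\ 3q+2,&\geq3q&2q+3,\ 2q+4,\\
&\geq4q+1&&3q+4
\end{array}
\]}
In the Atiyah--Hirzebruch spectral sequence, the kernel of $\pi_j^s\to H_j$ is built from the reduced mod $p$ homology in degrees $j-q+1$ and $j-2q+1$. Since $q\geq8$, none of these degrees appears in the third column of the corresponding row. So the stable Hurewicz map is injective in every case. For $k=2,3$ its target vanishes, by the second column.
\end{proof}

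\begin{lemma}\label{detect}
Two self-maps $f,g$ of a reduced manifold $M$ that induce the same map on $H_*(M)$ are homotopic.
\end{lemma}

\begin{proof}
Suppose that $f$ and $g$ are homotopic on the $(i-1)$-skeleton. They are homotopic on the $i$-skeleton if a difference class $\delta\in H^i(M;\pi_i(M))$ vanishes. By \eqref{homology}, this group is zero unless $i\in\{q,q+1,2q+1,2q+2,n\}$. For $i=q+1$ and $i=2q+2$ we have $\pi_i(M)=0$ by Lemma \ref{hurewicz}. In the other three cases $H_{i-1}(M)=0$, so $\delta$ is a homomorphism $H_i(M)\to\pi_i(M)$. Its composite with the Hurewicz map is $\pm(f_*-g_*)=0$. The Hurewicz map is injective in these degrees, so $\delta=0$.
\end{proof}

From now on, $(M,\varphi)$ is a reduced representative of the class in $\pi_n^s(K)$ with forms $(\theta,B)$. We identify $H^q(M;\F_p)$ with $U$ through $\varphi^*$.

\begin{lemma}\label{realize}
For each $(h,\varepsilon)\in\Aut^\pm(\theta,B)$ there is a diffeomorphism of $M$ of degree $\varepsilon$ that induces $h$ on $U$.
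\end{lemma}

\begin{proof}
Let $g\colon K\to K$ induce $h$ on $U$. The forms of $(M,g\varphi)$ are $(\varepsilon\theta,\varepsilon B)$, so $[M,g\varphi]=\varepsilon[M,\varphi]$ by Lemma \ref{bordism}. Hence there is a framed bordism $\Phi\colon W\to K$ between two copies $M_0$, $M_1$ of $M$ such that
\[
\Phi|_{M_0}=\varphi,\qquad\Phi|_{M_1}=g\varphi,\qquad[M_1]=\varepsilon[M_0]\ \text{ in }H_n(W).
\]
By surgery on the interior we make $\Phi$ $m$-connected. As $\varphi$ and $g\varphi$ are also $m$-connected, $W$ is simply connected and $H_j(W,M_0)=H_j(W,M_1)=0$ for $j<m$. Now $\dim W=2m+1$, so Lefschetz duality shows that $H^j(W,M_0;\pi)=0$ for every abelian group $\pi$, unless $j=m$ or $j=m+1$.

By Lemma \ref{hurewicz}, $\pi_{m-1}(M)=\pi_m(M)=0$. All the groups $H^j(W,M_0;\pi_{j-1}(M))$ therefore vanish, and there is a retraction $\rho\colon W\to M_0$. Its restriction $f\colon M_1\to M_0$ has degree $\varepsilon$. The maps $\varphi\rho$ and $\Phi$ agree on $M_0$, hence on $H^q(-;\F_p)$, and restricting to $M_1$ gives $f^*=h$. A self-map of degree $\pm1$ is onto in homology, hence bijective in homology, so $f$ is a homotopy equivalence.

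Together with a function $W\to[0,1]$ equal to $i$ on $M_i$, the retraction defines a degree one normal map $W\to M\times[0,1]$ that is a homotopy equivalence on the boundary. Simply connected surgery in the odd dimension $n+1$ is unobstructed, so surgery on the interior makes this map a homotopy equivalence. Then $W$ is an $h$-cobordism, and thus a product \cite{Mi}. The resulting diffeomorphism $M_1\to M_0$ is homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmforms}]
Take $M$ from Lemmas \ref{bordism} and \ref{existence}. By the naturality of \eqref{forms}, the assignment $f\mapsto(f^*|_U,\deg f)$ is an anti-homomorphism $\E(M)\to\Aut^\pm(\theta,B)$. By Lemma \ref{realize}, every element of the target comes from a diffeomorphism. If $f$ is in the kernel, it acts trivially on $H_q(M)$ and $H_n(M)$. It then acts trivially on $H^{q+1}(M)=\Ext(V,\Z)$ and, by duality, on $H_{2q+1}(M)$. So $f\simeq\id$ by Lemma \ref{detect}.
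\end{proof}

\section{From graphs to forms}\label{secgraph}

It remains to find pairs of forms with a prescribed finite group of symmetries.

\begin{definition}
Let $\G$ be a finite simple graph with at least one edge. Let $S$ consist of its vertices and one more element $0$, and put $U_\G=\bigoplus_{s\in S}U_s$ with $U_s=\F_p^3$. Define
\[
\theta_\G(a,b,c)=\sum_{s\in S}\det(a_s,b_s,c_s),\qquad B_\G(a,b)=\sum_{s,t\in S}a_s^{T}B_{st}b_t,
\]
where, for distinct vertices $v$ and $w$,
\begin{gather*}
B_{00}=\operatorname{diag}(0,1,2),\qquad B_{0v}=B_{v0}=B_{vv}=I,\\
B_{vw}=\begin{cases}J&\text{if $v$ and $w$ are adjacent,}\\0&\text{otherwise.}\end{cases}
\end{gather*}
Here $I$ is the identity matrix and $J$ is the matrix with all entries equal to $1$.
\end{definition}

\begin{proposition}\label{graphs}
$\Aut^\pm(\theta_\G,B_\G)\cong\Aut(\G)$.
\end{proposition}

\begin{proof}
An automorphism of $\G$ permutes the summands $U_v$ and preserves both forms. We show that every $(h,\varepsilon)\in\Aut^\pm(\theta_\G,B_\G)$ arises in this way.

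The rank of the bilinear form $\theta_\G(a,-,-)$ is twice the number of $s$ with $a_s\neq0$. So $h$ preserves the union of the $U_s$. A subspace contained in this union lies in a single summand. Hence there are a permutation $\sigma$ of $S$ and matrices $h_s\colon U_s\to U_{\sigma(s)}$ that describe $h$, and they satisfy
\[
\det h_s=\varepsilon,\qquad h_s^TB_{\sigma(s)\sigma(t)}h_t=\varepsilon B_{st}.
\]
The only singular diagonal block is $B_{00}$, so $\sigma(0)=0$. Comparing the blocks $B_{vw}$, we see that $\sigma\in\Aut(\G)$.

The block $B_{0v}$ gives $h_0^Th_v=\varepsilon I$. Taking determinants yields $\varepsilon^2=\varepsilon^3$, so $\varepsilon=1$. The block $B_{vv}$ gives $h_v^Th_v=I$, and therefore $h_v=h_0$ for every $v$. The orthogonal matrix $h_0$ preserves $B_{00}$, so it commutes with $\operatorname{diag}(0,1,2)$ and is diagonal with entries $\pm1$. As $\G$ has an edge, $h_0^TJh_0=J$, which forces $h_0=\pm I$. Finally, $\det h_0=1$ gives $h_0=I$.
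\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmanifold}]
By Theorem \ref{Frucht}, there are connected graphs $\G$ with arbitrarily many vertices and $\Aut(\G)\cong G$. For each of them with more than one vertex, Theorem \ref{thmforms} and Proposition \ref{graphs} provide a manifold $M$ with the stated properties and
\[
\E(M)\cong\Aut^\pm(\theta_\G,B_\G)\cong\Aut(\G)\cong G.
\]
The dimension of $H^q(M;\F_p)$ is $3|S|$, so graphs with different numbers of vertices give different homotopy types.
\end{proof}

\begin{remark}
We do not claim that $26$ is the least dimension in which closed simply connected manifolds realize all finite groups. The proof uses $p\geq5$ in an essential way, through the inequality $q\geq8$. Nor do we determine which infinite groups are realized integrally by finite complexes.
\end{remark}

\end{document}
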